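\documentclass[pre,preprint,english]{revtex4}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}
\title{Semiclassical unitarity beyond the Heisenberg time and the Riemann-Siegel lookalike formula for nonlinear chaotic maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Riemann-Siegel lookalike formula asserts that pseudo orbits of durations $T$ and $T_H-T$ give conjugate contributions to the spectral determinant, and that those longer than the Heisenberg time $T_H$ cancel. For systems whose trace formula is not exact, only heuristic derivations have been given. We prove both statements, with a power-law relative error, for the uncorrected Gutzwiller sum of analytic perturbed cat maps in an explicit, $\hbar$-independent range of nonlinearity. The main step shows that this sum is unitary to a higher order in $\hbar$ than it is accurate. Its zeros miss the unit circle by $O(\hbar^{1+\gamma})$, far less than the level spacing, where $\gamma$ approaches one for weak nonlinearity. We also show that the formula fails in its customary form: the mean counting function has to be shifted by a classical constant, which we determine. Extensions to coupled maps with any number of degrees of freedom are given.
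\end{abstract}
\maketitle

\section{Introduction}

Gutzwiller's trace formula \cite{Gut} turns the spectral determinant of a chaotic quantum system into a sum over pseudo orbits, that is, over finite collections of periodic orbits (POs). The quantum determinant is real, but nothing in the classical sum makes this evident. Berry and Keating imposed reality and obtained the Riemann-Siegel lookalike formula, in which the sum is cut at half the Heisenberg time $T_H$ and its complex conjugate is added \cite{BK}. Bogomolny reached a similar conclusion from a transfer operator that is unitary within the stationary-phase approximation \cite{Bog}. The formula is an essential input to the semiclassical theory of level statistics beyond $T_H$ \cite{KM,Mul}.

Whether the classical sum really has this property is a separate question. Each PO weight carries a relative error of order $\hbar T$. This is of order one at $T_H$, and exponentially many such terms are added. The unitarity of the quantum system therefore does not settle the matter, and for the baker map semiclassical violations of unitarity are well documented \cite{Tan}. The difficulty is absent where the trace formula is exact, as for linear cat maps \cite{Kea} and for quantum graphs, whose resummation is understood orbit by orbit \cite{Band,WGTR}.

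Waltner and Richter \cite{WR} proposed a mechanism for general chaotic systems, in which self-encounters act like the vertices of a graph. Their argument replaces action differences by ergodic averages and does not control the errors. A later review still lists semiclassical unitarity as an open problem \cite{RUT}.

Rigorous results stop short of the scale of the level spacing. Faure proved the trace formula for Anosov maps up to any multiple of $\ln(1/\hbar)$ \cite{Fau}; see Ref.~\cite{Moy} for recent work on flows at logarithmic times. Closest to the present paper, Faure and Tsujii \cite{FT} showed that the Gutzwiller sums of a symplectic Anosov map agree, up to an error decaying exponentially in time, with the traces of the powers of a finite matrix. Its spectrum lies in an annulus that shrinks to the unit circle as $\hbar\to0$. Related results hold for geodesic flows \cite{FT2,Fau2}. To our knowledge, neither a width below the level spacing nor a functional equation has been proved for a smooth chaotic system with an inexact trace formula.

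Here we prove both for perturbed cat maps, a standard model of generic quantum chaos \cite{BO,BoK}. This class is narrower than the one addressed in Ref.~\cite{WR}, but we use no averaging and no statistical hypothesis. The proof does not go through encounters. Like that of Riemann's functional equation it rests on Poisson summation, and it uses the unitarity of the discrete Fourier transform.

Section~\ref{gen} introduces the model and states the results, which are proved in Sec.~\ref{res}. Section~\ref{mb} treats coupled maps and Sec.~\ref{con} concludes. Two technical lemmas are proved in the appendices.

\section{General aspects of resummation}\label{gen}

\subsection{Spectral determinant}

We consider the area-preserving map $(x_{t-1},x_t)\mapsto(x_t,x_{t+1})$ given by
\begin{equation}\label{map}
x_{t+1}+x_{t-1}=a x_t+V'(x_t)\pmod{2\pi},
\end{equation}
with an integer $a\ge3$ and a real kick potential $V(x)=\sum_k\hat V_ke^{ikx}$. Our only hypothesis is that, for some $\sigma>0$,
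\begin{equation}\label{hyp}
2\sum_k|k|\,|\hat V_k|\,e^{\sigma|k|}<(a-2)\,\sigma .
\end{equation}
Every analytic $V$ satisfies this for large $a$. For $V=\epsilon\sin x$ it means $|\epsilon|<(a-2)/(2e)$. It implies $\kappa:=\sum_kk^2|\hat V_k|<a-2$, so the map is uniformly hyperbolic. We define positive exponents by $2\cosh\lambda_0=a$ and $2\cosh\lambda_\pm=a\pm\kappa$. Brackets $\langle\cdot\rangle$ denote the Liouville average over orbits of (\ref{map}).

Let $\hbar=2\pi/N$ with $N$ even, so that $T_H=N$. On the lattice $\Lambda=\hbar\mathbb Z/2\pi\mathbb Z$ the quantum map is the unitary matrix
\begin{equation}\label{U}
U_{x'x}=(iN)^{-1/2}\exp\frac i\hbar\Big(\frac a2x^2+V(x)-xx'\Big).
\end{equation}

On $n$-periodic sequences put $(Lx)_t=ax_t-x_{t+1}-x_{t-1}$ and $S(x)=\frac12x\cdot Lx+\sum_tV(x_t)$. Since $S$ is uniformly convex, $\nabla S(x)=2\pi m$ has exactly one solution for each $m$. The points of period $n$ thus correspond to the classes $m\in\mathbb Z^n/L\mathbb Z^n$. Their actions are $S_m=S(x)-2\pi m\cdot x$. By Hill's formula \cite{Hill} their monodromy matrices obey $|\det(1-M_m)|=\det S''(x)$. The Gutzwiller sums and the semiclassical determinant are
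\begin{equation}\label{zeta}
F_n=\sum_m\frac{e^{iS_m/\hbar}}{|\det(1-M_m)|^{1/2}},\qquad
\zeta(z)=\exp\Big(-\sum_{n\ge1}\frac{F_n}nz^n\Big)=\sum_{n\ge0}c_nz^n .
\end{equation}
Thus $c_n$ is the total contribution of the pseudo orbits of duration $n$, repetitions included. It contains only classical actions and stabilities.

Given a phase $\Theta$, define the mean counting function by $2\pi\overline N(\omega)=N\omega+\Theta$, and set
\begin{equation}\label{Delta}
\Delta(\omega)=e^{-i\pi\overline N(\omega)}\sum_{n\ge0}c_ne^{in\omega},\qquad
\Delta_{\rm res}(\omega)=e^{-i\pi\overline N(\omega)}\sideset{}{'}\sum_{n\le N/2}c_ne^{in\omega}+{\rm c.c.}
\end{equation}
The prime halves the term $n=N/2$. The lookalike formula is the statement $\Delta\approx\Delta_{\rm res}$. The customary choice $e^{i\Theta}=\det(-U)$ is the one that makes the quantum determinant real.

\subsection{Statement of the results}

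On the infinite line, $L^{-1}$ has the kernel $G_j=e^{-\lambda_0|j|}/(2\sinh\lambda_0)$, and $\sum_jG_j=1/(a-2)$. By (\ref{hyp}) we can fix $0<\mu<\lambda_0$ such that
\begin{equation}\label{g}
2g\sum_k|k|\,|\hat V_k|\,e^{\sigma|k|}<\sigma,\qquad g:=\sum_jG_je^{\mu|j|}.
\end{equation}
We put $\gamma=\mu/\lambda_+\in(0,1)$ and fix any $0<\delta<\gamma/2$. If $V$ is scaled to zero, $\gamma$ can be taken arbitrarily close to one. Throughout, $N$ is sufficiently large, and the constants $C$ and $R>1$ are independent of $N$ and of all times.

\begin{theorem}[Unitarity]\label{t1}
The function $\zeta$ is analytic for $|z|\le R$, and there
\begin{equation}\label{fact}
\zeta(z)=e^{h(z)}\det(1-z\tilde U),\qquad |h(z)|\le CN^{-\delta},
\end{equation}
with $h$ analytic and an $N\times N$ matrix $\tilde U$ that satisfies
\begin{equation}\label{unit}
\|\tilde U^\dagger\tilde U-1\|\le CN^{-1-\gamma}.
\end{equation}
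\end{theorem}

Hence $\zeta$ has exactly $N$ zeros in this disc, and each lies within $O(N^{-\gamma})$ level spacings of the unit circle. In the time domain, $F_n=\sum_{j=1}^N\xi_j^n+O(nN^{-\delta}R^{-n})$, where the eigenvalues $\xi_j$ of $\tilde U$ satisfy $|\xi_j|^n\to1$ for all $n\ll T_H^{1+\gamma}$.

For the second result let $\mathcal G=(L+{\rm diag}\,V''(x_t))^{-1}$ be the Green function along an infinite orbit, and define the classical constant
\begin{equation}\label{chi}
\chi=\Big\langle\tfrac18V''''(x_0)\mathcal G_{00}^2-\sum_{t\in\mathbb Z}V'''(x_0)V'''(x_t)\big(\tfrac18\mathcal G_{00}\mathcal G_{0t}\mathcal G_{tt}+\tfrac1{12}\mathcal G_{0t}^3\big)\Big\rangle .
\end{equation}
We write $\|\cdot\|_p$ for the $L^p$ norm with respect to $d\omega/2\pi$.

\begin{theorem}[Resummation]\label{t2}
Let $e^{i\Theta}=e^{2\pi i\chi}\det(-U)$.
\begin{enumerate}
\item Complementary durations give conjugate contributions:
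\[
\sum_{n=0}^N|c_{N-n}-e^{i\Theta}\overline{c_n}|^2\le CN^{-2\delta}\sum_{n\ge0}|c_n|^2 .
\]
\item Long pseudo orbits cancel: $|c_n|\le CN^{-\delta}R^{-(n-N)}\|\Delta\|_1$ for all $n>N$.
\item The lookalike formula holds: $\|\Delta-\Delta_{\rm res}\|_p\le CN^{-\delta}\|\Delta\|_p$ for all $1\le p\le\infty$.
\item For $V=\epsilon V_1$ and $\epsilon\to0$,
\begin{equation}\label{chi2}
\chi=\frac{\epsilon^2\,\langle V_1'''(x_0)^2\rangle}{24\,(a^2-4)^{3/2}}+o(\epsilon^2).
\end{equation}
For nonconstant $V_1$ and small fixed $\epsilon\ne0$, item 3 is false with the customary phase.
\end{enumerate}
\end{theorem}

Items 1 and 2 are quantitative versions of the two conclusions argued for in Ref.~\cite{WR}.

\section{Resummation for nonlinear maps}\label{res}

\subsection{Outline}

We do not approximate the quantum trace. Instead, in Subsec.~\ref{s1} we modify the amplitude of the lattice path sum so that its value is exactly $F_n$, for every $n$. The modification is of order $\hbar$ per time step and has an exponentially short memory. In Subsec.~\ref{s2} we absorb this memory into a matrix $\tilde U$.

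To first order the modification is a pure phase. At that order, unitarity can fail only because positions at different times do not commute. These commutators are of size $\hbar e^{\lambda_+t}$ and are weighted by the memory $e^{-\mu t}$, which produces the extra factor $\hbar^\gamma$ (Subsec.~\ref{s3}). Theorem~\ref{t2} is deduced in Subsecs.~\ref{s4} and \ref{s5}.

\subsection{Periodic-orbit sums as lattice sums}\label{s1}

For a function on a torus, let $\|f\|_*$ be the sum of the moduli of its Fourier coefficients. This norm is submultiplicative. With $Z={\rm diag}(e^{ix})$, define
\begin{equation}\label{tau}
\tau_n(f)=(iN)^{-n/2}\sum_{x\in\Lambda^n}f(x)e^{iS(x)/\hbar},\quad\text{so that}\quad
\tau_n(e^{ik\cdot x})=\Tr\,(UZ^{k_{n-1}}\cdots UZ^{k_0}).
\end{equation}
We look for $\alpha_n$ with $\tau_n(\alpha_n)=F_n$. To control it uniformly in $n$ we use a Hamilton-Jacobi flow, following the approach of Brydges and Kennedy to cluster expansions \cite{BrK}.

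An \emph{interaction} is a sequence $f=(f_\ell)_{\ell\ge0}$ of periodic functions $f_\ell(x_0,\dots,x_\ell)$. Its sum on the ring $\mathbb Z/n\mathbb Z$ and its norm are
\begin{equation}\label{norm}
[f]_n(x)=\sum_{t=0}^{n-1}\sum_\ell f_\ell(x_t,\dots,x_{t+\ell}),\qquad
\|f\|_\sigma=\sum_\ell\sum_{k\in\mathbb Z^{\ell+1}}|\hat f_\ell(k)|\,e^{\mu\ell+\sigma|k|},
\end{equation}
where $|k|=\sum_t|k_t|$. We regard $V$ as an interaction with only an $\ell=0$ term.

We need two operations. The operator $D_n$ multiplies $\hat f_\ell(k)$ by $-\sum_{t,t'}k_tk_{t'}\sum_{j\in\mathbb Z}G_{t-t'+jn}$; for $n=\infty$ only $j=0$ is kept. The symmetric bilinear map $\Gamma(f,f')$ is a sum over $\ell,\ell'$, over $t\le\ell$ and $t'\le\ell'$, and over $j\in\mathbb Z$. For each choice, translate $f'_{\ell'}$ so that its variable number $t'$ sits at site $t+j$, and form $G_j\,\partial_tf_\ell\,\partial_{t'}f'_{\ell'}$. Assign this product to the smallest interval containing both factors, shifted to start at $0$. The length of that interval is at most $\ell+\ell'+|j|$. Since $L^{-1}$ on the ring is the periodization of $G$,
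\begin{equation}\label{wrap}
[D_nf]_n=\nabla\cdot L^{-1}\nabla[f]_n,\qquad[\Gamma(f,f')]_n=\nabla[f]_n\cdot L^{-1}\nabla[f']_n .
\end{equation}

Consider for $0\le s\le1$ the equations
\begin{align}
\partial_su&=-\tfrac12\Gamma(u,u),\label{eu}\\
\partial_sv&=-\Gamma(u,v)+\tfrac12D_nu,\label{ev}\\
\partial_sr&=\tfrac{i\hbar}2D_nr-\Gamma(u+i\hbar v,r)-\tfrac{\hbar^2}2\Gamma(r,r)+\tfrac12\Gamma(v,v)-\tfrac12D_nv,\label{er}
\end{align}
with $u(0)=V$, $v(0)=0$ and the \emph{final} condition $r(1)=0$. Appendix~\ref{aA} proves the following.

\begin{lemma}\label{l1}
There is $\sigma'>0$ such that, for small real $\hbar\ge0$ and $1\le n\le\infty$, these equations have solutions bounded in $\|\cdot\|_{\sigma'}$ uniformly in $s,n,\hbar$. Let $r^{(n)}=r(0)$, and let $b^{(n)}$ be its value for $\hbar=0$. Then $b^{(n)}$ is real and
\begin{equation}\label{l1e}
\|r^{(n)}-b^{(n)}\|_{\sigma'}\le C\hbar,\qquad\sum_\ell\|r^{(n)}_\ell-r^{(\infty)}_\ell\|_*\le Ce^{-\mu n}.
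\end{equation}
\end{lemma}

By (\ref{eu})--(\ref{er}), $W=u+i\hbar v+\hbar^2r$ obeys
\begin{equation}\label{W}
\partial_sW=\tfrac{i\hbar}2D_nW-\tfrac12\Gamma(W,W).
\end{equation}
Hence $\psi_s=\exp(i[W]_n/\hbar)$ solves a free Schr\"odinger equation on the $n$-torus, and
\begin{equation}\label{free}
\hat\psi_1(k)=e^{-i\hbar k\cdot L^{-1}k/2}\,\hat\psi_0(k),\qquad
\psi_0=\alpha_ne^{i[V]_n/\hbar},\qquad\alpha_n:=e^{i\hbar[r^{(n)}]_n}.
\end{equation}
On the other hand, $\psi_1$ is classical because $r(1)=0$. The characteristics of (\ref{eu}) on the ring are $y=x+sL^{-1}\nabla[V]_n(x)$. Along them $[u]_n$ grows at the rate $\frac12\nabla[V]_n\cdot L^{-1}\nabla[V]_n$. By (\ref{ev}) and Liouville's formula, $e^{2[v]_n}=\det(\partial y/\partial x)$. At $s=1$ we have $y=L^{-1}p$ with $p=\nabla S(x)$, and therefore
\begin{equation}\label{wkb}
(\det L)^{-1/2}e^{-ip\cdot L^{-1}p/2\hbar}\,\psi_1(L^{-1}p)=\big(\det S''(x)\big)^{-1/2}e^{i(S(x)-p\cdot x)/\hbar}.
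\end{equation}

Poisson summation enters through the reciprocity law for Gauss sums \cite{DT}. For even $N$, a positive definite symmetric integer matrix $L$ and $k\in\mathbb Z^n$, it reads
\begin{equation}\label{rec}
(iN)^{-n/2}\sum_{x\in\Lambda^n}e^{ix\cdot Lx/2\hbar+ik\cdot x}
=(\det L)^{-1/2}\!\!\sum_{m\in\mathbb Z^n/L\mathbb Z^n}\!\!e^{-ip\cdot L^{-1}p/2\hbar}\Big|_{p=2\pi m-\hbar k}.
\end{equation}
Apply it to each Fourier mode of $\psi_0e^{ik\cdot x}$ and use (\ref{free}). This shows that $\tau_n(\alpha_ne^{ik\cdot x})$ is the sum of (\ref{wkb}) over $p=2\pi m-\hbar k$. For $k=0$ we obtain the exact identity
\begin{equation}\label{exact}
F_n=\tau_n(\alpha_n)\qquad\text{for all }n\ge1 .
\end{equation}

For general $k$ the sum has $\det L\le e^{\lambda_0n}$ terms, and $\det S''\ge\det(L-\kappa)\ge e^{\lambda_-n}/C$. Write $f=\alpha_n(f/\alpha_n)$ and note that $\|1/\alpha_n\|_*\le e^{C\hbar n}\le e^{\lambda_-n/2}$. Together with the trivial bound from (\ref{tau}), this gives
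\begin{equation}\label{taub}
|\tau_n(f)|\le C\min(N,e^{\lambda_+n})\,\|f\|_* .
\end{equation}

\subsection{Reduction to a finite matrix}\label{s2}

From now on $r=r^{(\infty)}$ and $b=b^{(\infty)}$. Fix $\delta<\delta'<\gamma/2$, and choose $R$ with $0<\ln R<\mu-2\delta'\lambda_+$.

By (\ref{l1e}), replacing $r^{(n)}$ by $r$ changes $\alpha_n$ by at most $C\hbar ne^{-(\mu-C\hbar)n}$ in $\|\cdot\|_*$. Now expand every factor $\exp(i\hbar r_\ell(x_t,\dots,x_{t+\ell}))$ in its power series. Each term of the product is labelled by a collection of intervals, and an interval of length $\ell$ covers $\ell$ consecutive bonds of the ring. Collections covering all bonds have total length at least $n$. Their total norm is therefore at most $e^{-\mu n}(e^{C\hbar n}-1)$.

In all other terms the uncovered bonds cut the ring into blocks, and the sum factorizes over the blocks. A block of $m$ sites has the weight $w_m(x_0,\dots,x_{m-1})$, the sum over collections inside it that cover its $m-1$ bonds. This weight does not depend on $n$. Its terms of order zero and one are $\delta_{m1}$ and $i\hbar r_{m-1}$. The others have total norm at most $e^{-\mu(m-1)}(e^{y}-1-y)$ with $y=\hbar m\|r\|_{\sigma'}$. Hence
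\begin{equation}\label{w}
\|w_m-\delta_{m1}-i\hbar b_{m-1}\|_*\le C\hbar^2m^2e^{-(\mu-C\hbar)m}.
\end{equation}

Set $K_m=\sum_k\hat w_m(k)\,UZ^{k_{m-1}}\cdots UZ^{k_0}$. A cutting into $q$ blocks with one block marked is specified by a starting site and the block sizes. So (\ref{exact}) becomes
\begin{equation}
F_n=\varepsilon_n+\sum_{q\ge1}\frac nq\sum_{m_1+\dots+m_q=n}\Tr\,(K_{m_q}\cdots K_{m_1}),
\end{equation}
where $\varepsilon_n$ collects the two errors above. Summing over $n$ gives, for small $z$,
\begin{equation}\label{detK}
\zeta(z)=\exp\Big(-\sum_n\frac{\varepsilon_n}nz^n\Big)\det\Big(1-\sum_mz^mK_m\Big).
\end{equation}
By (\ref{taub}) and $\min(N,e^{\lambda_+n})\le N^{1-\delta'}e^{\delta'\lambda_+n}$, the exponent is $O(N^{-\delta'})$ for $|z|\le R$. Both factors are analytic there.

Next we solve $\sum_mK_mY^m=1$ for a matrix $Y$. With $\Sigma_m=K_m-\delta_{m1}U$ this reads $Y=U^{-1}-U^{-1}\sum_m\Sigma_mY^m$. By (\ref{w}), $\sum_mmR^m\|\Sigma_m\|\le C\hbar$. The right-hand side is thus a contraction of the ball $\|Y-U^{-1}\|\le R-1$, and its fixed point is $Y=U^{-1}+O(\hbar)$. Define $\tilde U=Y^{-1}$. Then
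\begin{equation}\label{E}
1-\sum_mz^mK_m=\sum_mK_m(Y^m-z^m)=E(z)(1-z\tilde U),\quad
E(z)=1+\sum_{m>j\ge1}z^jK_mY^{m-j}.
\end{equation}
This is the factorization (\ref{fact}), with $h=\ln\det E+O(N^{-\delta'})$.

To expand it, put $Z_t=U^{-t}ZU^t$ and
\begin{equation}
O_k=Z_0^{k_\ell}Z_{-1}^{k_{\ell-1}}\cdots Z_{-\ell}^{k_0},\qquad
B_\ell=\sum_{k\in\mathbb Z^{\ell+1}}\hat b_\ell(k)O_k,\qquad B=\sum_\ell B_\ell .
\end{equation}
Up to the error in (\ref{w}), $\Sigma_{\ell+1}=i\hbar UB_\ell U^\ell$. Moreover $\tilde U=\sum_mK_mY^{m-1}$ and $\|Y^m-U^{-m}\|\le C\hbar me^{C\hbar m}$. Using $N\hbar^2=2\pi\hbar$ for the traces of the remainders, we find
\begin{align}
\tilde U&=U(1+i\hbar B)+O(\hbar^2),\label{Ut}\\
\ln\det E(z)&=i\hbar\sum_{\ell\ge j\ge1}z^j\Tr\,(U^jB_\ell)+O(\hbar),\qquad|z|\le R.\label{lnE}
\end{align}

\subsection{Commutators and unitarity}\label{s3}

\begin{lemma}\label{l2}
For $k\in\mathbb Z^{\ell+1}$ and $1\le j\le\ell$,
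\begin{align}
\|O_k^\dagger-O_{-k}\|&\le C\hbar\,|k|^2e^{\lambda_+\ell},\label{a}\\
|N^{-1}\Tr O_k-\langle e^{ik\cdot x}\rangle|&\le C\hbar^{1/2}|k|\,e^{\lambda_+\ell},\label{b}\\
|\Tr\,(U^jO_k)|&\le C(1+|k|)\,e^{2\lambda_+\ell}\sqrt{\ln N}.\label{c}
\end{align}
The first two bounds also hold for $\ell=0$.
\end{lemma}

\emph{Proof.} From (\ref{U}), $X:=Z_{-1}$ is the shift $|x\rangle\mapsto|x+\hbar\rangle$, so $ZX=e^{i\hbar}XZ$. Also $Z_1=e^{-ia\hbar/2}X^{-1}Z^ae^{iH_0}$, where $H_0={\rm diag}\,[(V(x)-V(x-\hbar))/\hbar]$. Put $H_t=U^{-t}H_0U^t$ and $Q_t=Z_{t-1}^{-1}Z_t$. Up to scalar phases $1+O(\hbar)$,
\[
Z_{t+1}=Q_tZ_t^{a-1}e^{iH_t},\qquad Q_{t+1}=Q_tZ_t^{a-2}e^{iH_t}.
\]
The quantity $\rho(\cdot)=\|[\,\cdot\,,Z_0]\|$ is subadditive on products of unitaries and unchanged by inversion. The Fourier series of $H_t$ gives $\rho(e^{iH_t})\le\kappa\rho(Z_t)$. Hence, componentwise,
\begin{equation}\label{recu}
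\begin{pmatrix}\rho(Z_{t+1})\\\rho(Q_{t+1})\end{pmatrix}\le
\begin{pmatrix}a-1+\kappa&1\\a-2+\kappa&1\end{pmatrix}
\begin{pmatrix}\rho(Z_t)\\\rho(Q_t)\end{pmatrix}.
\end{equation}
The matrix has eigenvalues $e^{\pm\lambda_+}$, and the initial values are at most $\hbar$. Thus $\|[Z_t,Z_{t'}]\|\le C\hbar e^{\lambda_+|t-t'|}$. The products $O_k^\dagger$ and $O_{-k}$ contain the same $|k|$ factors in opposite order, which proves (\ref{a}).

For (\ref{b}), take a normalized tent-shaped state of width $\sqrt N$ sites centred at $0$, and its $N^2$ translates by $Z^\nu X^{\nu'}$. The average of their projectors is $N^{-1}$ times the identity. Their centres $(x_{-1},x_0)$ run through $\Lambda^2$. For one translate $\phi$, let $(x_t)$ be the orbit of its centre, and redefine
\[
\rho(Z_t)=\|(Z_t-e^{ix_t})\phi\|,\qquad\rho(Q_t)=\|(Q_t-e^{i(x_t-x_{t-1})})\phi\| .
\]
Such deviations are again subadditive on products. So (\ref{recu}) holds with an additional term $O(\hbar)$, and the initial values are $O(\hbar^{1/2})$. The expectation of $U^{-\ell}O_kU^\ell$ in $\phi$ is therefore $e^{ik\cdot x}+O(\hbar^{1/2}|k|e^{\lambda_+\ell})$. Replacing the average over $\Lambda^2$ by the integral costs $O(\hbar|k|e^{\lambda_+\ell})$.

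For (\ref{c}), expand $O_k=\sum\beta_{\nu\nu'}Z^\nu X^{\nu'}$ over $-N/2<\nu,\nu'\le N/2$. These matrices are orthonormal for the normalized trace. Parseval's identity for $O_k$, $[Z,O_k]$ and $[X,O_k]$ gives
\[
\sum(1+\nu^2+\nu'^2)|\beta_{\nu\nu'}|^2\le C(1+|k|)^2e^{2\lambda_+\ell}.
\]
By Cauchy-Schwarz, $\sum|\beta_{\nu\nu'}|\le C(1+|k|)e^{\lambda_+\ell}\sqrt{\ln N}$. Finally, $\Tr(U^jZ^\nu X^{\nu'})=\Tr(U^{j-1}Z^\nu UZ^{\nu'})$ has the form (\ref{tau}). By (\ref{taub}) it is at most $Ce^{\lambda_+j}$ in modulus. $\square$

We can now complete the proof of Theorem~\ref{t1}. Since $b$ is real, $\overline{\hat b_\ell(k)}=\hat b_\ell(-k)$. Using (\ref{a}), $\min(1,y)\le y^\gamma$ and $\gamma\lambda_+=\mu$, we get
\begin{equation}\label{key}
\|B-B^\dagger\|\le C\sum_{\ell,k}|\hat b_\ell(k)|\min(1,\hbar|k|^2e^{\lambda_+\ell})
\le C\hbar^\gamma\sum_{\ell,k}|\hat b_\ell(k)|\,|k|^{2\gamma}e^{\mu\ell}\le C\hbar^\gamma .
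\end{equation}
By (\ref{Ut}), $\tilde U^\dagger\tilde U-1=i\hbar(B-B^\dagger)+O(\hbar^2)$, which yields (\ref{unit}).

Interpolating between (\ref{c}) and the trivial bound $N$ gives
\[
|\Tr(U^jO_k)|\le C(1+|k|)N^{1-\delta'}e^{2\delta'\lambda_+\ell}\sqrt{\ln N}.
\]
By the choice of $R$, the right-hand side of (\ref{lnE}) is then $O(N^{-\delta'}\sqrt{\ln N})$. Hence $|h|\le CN^{-\delta}$, and Theorem~\ref{t1} is proved.

Applying the estimate (\ref{key}) to (\ref{b}) in place of (\ref{a}) gives $N^{-1}\Tr B=\sum_\ell\langle b_\ell\rangle+O(N^{-\gamma/2})$. Subsection~\ref{s5} shows that $\sum_\ell\langle b_\ell\rangle=\chi$. With (\ref{Ut}) and $\hbar N=2\pi$ we obtain
\begin{equation}\label{det}
\det\tilde U=e^{2\pi i\chi}\det U\,\big(1+O(N^{-\gamma/2})\big).
\end{equation}

\subsection{Complementary and long pseudo orbits}\label{s4}

We have no information on the clustering of the zeros. The following lemma, proved in Appendix~\ref{aB}, requires none.

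\begin{lemma}\label{l3}
Let $P(z)=\prod_{j=1}^N(1-z\xi_j)$ and $P_0(z)=\prod_{j=1}^N(1-ze^{i\theta_j})$, with real $\theta_j$ and $|\xi_j-e^{i\theta_j}|\le\eta/N$. If $\eta\ln N$ is sufficiently small, then $\|P-P_0\|_p\le C\eta\ln N\,\|P_0\|_p$ on the unit circle for all $1\le p\le\infty$.
\end{lemma}

Take $P(z)=\det(1-z\tilde U)$ and $\theta_j=\arg\xi_j$, so that $\eta=CN^{-\gamma}$. With (\ref{fact}),
\begin{equation}\label{close}
\|\zeta-P_0\|_p\le CN^{-\delta}\|P_0\|_p .
\end{equation}
In particular $\zeta$, $P$ and $P_0$ have comparable norms. The coefficients $p_n$ of $P_0$ obey $p_{N-n}=p_N\overline{p_n}$ exactly, and $p_N=e^{i\Theta}+O(N^{-\gamma/2})$ by (\ref{det}). Item 1 of Theorem~\ref{t2} now follows from (\ref{close}) with $p=2$ and Parseval's identity.

The coefficients of $P$ are bounded by $\|P\|_1$ and vanish beyond degree $N$. By Cauchy's estimate, the $j$th coefficient of $e^h$ is $O(N^{-\delta}R^{-j})$ for $j\ge1$. Multiplying the two series gives item 2.

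Finally, $e^{i\pi\overline N}\Delta_{\rm res}=\sum'_{n\le N/2}(c_nz^n+e^{i\Theta}\overline{c_n}z^{N-n})$ at $z=e^{i\omega}$. This is a real-linear operation on $\zeta$. Its norm on $L^p$ is $O(\ln N)$, by the $L^1$ bound on the Dirichlet kernel. It reproduces $P_0$ with relative error $O(N^{-\gamma/2}\ln N)$. Item 3 follows from (\ref{close}), used with a slightly larger $\delta$ to absorb the logarithm.

\subsection{The shift of the counting function}\label{s5}

For fixed $n$, Eq.~(\ref{free}) expresses $\psi_1$ as a Fresnel integral with phase $S(x)-p\cdot x$ and amplitude $\alpha_n=1+i\hbar[b^{(n)}]_n+O(\hbar^2)$. By (\ref{wkb}) this integral equals its leading stationary-phase term, so its first correction vanishes. The standard formula for that correction (Ref.~\cite{Hor}, Theorem 7.7.5) gives
\begin{equation}\label{bform}
[b^{(n)}]_n=\sum_t\tfrac18V''''(x_t)\mathcal G_{tt}^2-\sum_{t,t'}V'''(x_t)V'''(x_{t'})\big(\tfrac18\mathcal G_{tt}\mathcal G_{tt'}\mathcal G_{t't'}+\tfrac1{12}\mathcal G_{tt'}^3\big)
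\end{equation}
for all $x$, here with $\mathcal G=S''(x)^{-1}$. Up to sign this is the first $\hbar$ correction to the trace formula, studied in Ref.~\cite{GA}.

Insert $n$ consecutive points of an orbit into (\ref{bform}), average, and divide by $n$. The Neumann series bounds $\mathcal G$ entrywise by $(L-\kappa)^{-1}$. Hence $\mathcal G$ decays exponentially and depends exponentially weakly on distant sites, so closing the ring costs only $O(1/n)$. By (\ref{l1e}) the limit $n\to\infty$ gives $\sum_\ell\langle b_\ell\rangle=\chi$.

Now let $V=\epsilon V_1$. We have $\langle V''''(x_0)\rangle=0$ and $\mathcal G_{00}=G_0-\sum_tG_t^2V''(x_t)+O(\epsilon^2)$. For the linear map and $t\ne0$, the pair $(x_0,x_t)$ is uniformly distributed. By dominated convergence only $t=0$ contributes to (\ref{chi}) at order $\epsilon^2$, and
\[
\chi=-\tfrac14G_0^3\langle V''''V''\rangle-\tfrac5{24}G_0^3\langle V'''^2\rangle+o(\epsilon^2)=\tfrac1{24}G_0^3\langle V'''^2\rangle+o(\epsilon^2).
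\]
Since $G_0=(a^2-4)^{-1/2}$, this is (\ref{chi2}). The customary phase replaces $\Delta$ by $e^{i\pi\chi}\Delta$. By item 3, the imaginary part of that function has relative norm tending to $|\sin\pi\chi|\ne0$. No real function can approximate it, and item 4 follows.

The error in (\ref{unit}) cannot be dropped either. Take $a=3$ and $V=\epsilon\cos x$ at fixed $N$. Linearizing (\ref{W}) gives $W(0)=e^{i\vartheta}(1-i\vartheta)V+O(\epsilon^2)$ with $\vartheta=\hbar G_0/2$. Hence $\tilde U=U_0(1+iW(0)/\hbar)+O(\epsilon^2)$, where $U_0$ is the unperturbed map. By (\ref{rec}), $\Tr(U_0Z^{\pm1})=e^{-i\hbar/2}$, so
\[
\Tr\tilde U-\overline{\Tr\tilde U^{-1}}=-2\epsilon\hbar^{-1}(\sin\vartheta-\vartheta\cos\vartheta)\,e^{-i\hbar/2}+O(\epsilon^2).
\]
For small $\epsilon\neq0$ some zeros therefore lie off the unit circle. The coefficient of $\epsilon$ is of order $\hbar^2$, which matches the limit $\gamma\to1$ in (\ref{unit}).

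\section{Implications for many-body dynamics}\label{mb}

Consider $d$ coupled maps, as in Ref.~\cite{GO},
\[
x_{t+1}+x_{t-1}=Ax_t+\nabla V(x_t),\qquad x_t\in(\mathbb R/2\pi\mathbb Z)^d .
\]
Here $A$ is a symmetric integer matrix with smallest eigenvalue $a>2$, and (\ref{hyp}) is assumed with $k\in\mathbb Z^d$. We keep $d$ fixed, so $T_H=N^d$. The level spacing is now of order $\hbar^d$, and the two parts of the resummation need separate treatment.

\begin{theorem}\label{t3}
(i) For every $d$, the uncorrected pseudo-orbit sums satisfy $|c_n|\le R^{-(n-T_H)}e^{o(T_H)}$ uniformly in $n$. They are thus exponentially small for $n\ge(1+\varepsilon)T_H$, for any fixed $\varepsilon>0$.

(ii) Let the logarithm of each PO weight include its stationary-phase corrections through order $\hbar^J$, with $J\ge d$. Then items 1--3 of Theorem~\ref{t2} hold with the customary phase, with $T_H$ as the degree, and with $N^{d-J-1}\ln^2N$ in place of $N^{-\delta}$.
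\end{theorem}

\emph{Proof.} The $G_j$ are now matrices whose norms are the scalar $G_j$ for the eigenvalue $a$. Lemma~\ref{l1}, the identity (\ref{exact}) and the factorization (\ref{detK}), (\ref{E}) therefore carry over. In (\ref{taub}) the minimum becomes $\min(T_H,C^n)$. We do not use Lemma~\ref{l2}. Bounding each trace by $T_H$ times the operator norm gives $\tilde U=U+O(\hbar)$ and $|h|\le C\hbar T_H$.

For (i), on $|z|=R$ write
\[
|\det(1-z\tilde U)|=R^{T_H}|\det\tilde U|\,\Big|\exp\Big(-\sum_{j\ge1}\frac{\Tr Y^j}{jz^j}\Big)\Big| .
\]
Here $|\det\tilde U|=e^{O(\hbar T_H)}$ and $|\Tr Y^j|\le T_He^{C\hbar j}$. For each fixed $j$, $|\Tr Y^j|\le|\tau_j(1)|+O(\hbar T_H)=o(T_H)$. By dominated convergence $|\zeta|\le R^{T_H}e^{o(T_H)}$ on this circle, and Cauchy's estimate gives (i).

For (ii), insert $W=\sum_{j=0}^{J+1}\hbar^jW_j+\hbar^{J+2}r$ into (\ref{W}), with $W_0=u$ and $r(1)=0$. For $j\ge1$ we set $W_j(0)=0$ and
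\[
\partial_sW_j=-\Gamma(u,W_j)+\tfrac i2D_nW_{j-1}-\tfrac12\sum_{0<l<j}\Gamma(W_l,W_{j-l}).
\]
These equations have the form (\ref{ev}). The equation for $r$ has the form (\ref{er}), with drift $u+O(\hbar)$, a quadratic term of order $\hbar^{J+2}$ and a bounded source. Appendix~\ref{aA} applies, with one more small loss of width for each $j$. Now $\alpha_n=\exp(i\hbar^{J+1}[r^{(n)}]_n)$, so $\psi_1$ carries exactly the corrected weights. Subsection~\ref{s2} gives $\tilde U=U+O(\hbar^{J+1})$. Both $h$ and $\ln\det(U^{-1}\tilde U)$ are then $O(\eta)$ with $\eta=T_H\hbar^{J+1}$, and Subsec.~\ref{s4} applies with this $\eta$. $\square$

\section{Conclusions}\label{con}

For perturbed cat maps satisfying (\ref{hyp}), the bare Gutzwiller sum remains unitary for all times $n\ll T_H^{1+\gamma}$. Its pseudo orbits obey the Riemann-Siegel lookalike formula with a power-law relative error. The reason is that the leading semiclassical error is a phase with a short memory. That phase displaces the zeros along the unit circle, on average by the fraction $\chi$ of a spacing. Radial displacements require either a higher order in $\hbar$ or a commutator of positions at different times. The constant $\chi$ involves third and fourth derivatives of the action, which do not enter a description of encounters by linearized dynamics.

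We have not proved random-matrix statistics or the value of the form-factor plateau, since both need information on the spacings of the zeros. General Anosov maps and flows also remain open. So does the question whether, for $d\ge2$, complementary pseudo orbits are conjugate without $\hbar$ corrections.

\appendix
\section{Estimates for the flow}\label{aA}

Let $\|f\|'$ and $\|f\|''$ denote the norm (\ref{norm}) with extra weights $|k|$ and $|k|^2$. They are bounded by a constant times the norm at any larger width $\sigma$. At a common width, the definitions give
\begin{gather}
\|\Gamma(f,\varphi)\|\le g\|f\|'\|\varphi\|',\qquad
\|\Gamma(f,\varphi)\|'\le g\big(\|f\|''\|\varphi\|'+\|f\|'\|\varphi\|''\big),\label{A1}\\
\|D_nf\|\le g\|f\|'',\qquad\|(D_n-D_\infty)f\|^{\mu=0}\le ge^{-\mu n}\|f\|''.\label{A2}
\end{gather}
The superscript means that the weight $e^{\mu\ell}$ is omitted. The last bound holds because $|t-t'+jn|\ge n-\ell$ for $j\ne0$.

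All our equations have the form
\begin{equation}\label{A3}
\partial_sf=i\Omega f+\Gamma(\varphi,f)+\tfrac\eta2\Gamma(f,f)+q,
\end{equation}
where $\Omega$ is a real multiple of $D_n$ and $\eta$ is a constant. Measure all quantities at time $s$ at a shrinking width $\sigma_*-\beta s>0$. The term $i\Omega f$ does not change the modulus of any Fourier coefficient. By (\ref{A1}), therefore,
\begin{align}
\tfrac d{ds}\|f\|&\le-\big(\beta-g\|\varphi\|'-g|\eta|\|f\|'\big)\|f\|'+\|q\|,\label{A4}\\
\tfrac d{ds}\|f\|'&\le-\big(\beta-g\|\varphi\|'-g|\eta|\|f\|'\big)\|f\|''+g\|\varphi\|''\|f\|'+\|q\|'.\label{A5}
\end{align}
Put $\Phi=(\|f(0)\|'+\sup\|q\|')\exp(g\sup\|\varphi\|'')$, and suppose that
\begin{equation}\label{A6}
g\big(\sup\|\varphi\|'+|\eta|\Phi\big)<\beta .
\end{equation}
We claim that (\ref{A3}) then has a solution on $[0,1]$ with
\begin{equation}\label{A7}
\|f\|'\le\Phi,\qquad\|f\|\le\|f(0)\|+\sup\|q\| .
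\end{equation}

Project the equation onto the finitely many coefficients with $\ell,|k|\le M$. The inequalities (\ref{A4}) and (\ref{A5}) persist. By continuity and Gronwall's lemma the bracket in them stays positive, so (\ref{A7}) holds uniformly in $M$. Each coefficient is then equicontinuous in $s$, and a subsequence converges coefficientwise as $M\to\infty$. By (\ref{A7}) it converges in norm at smaller width and smaller $\mu$, where $\Gamma$ is continuous. The limit solves (\ref{A3}) and obeys (\ref{A7}).

For $\eta=0$, the second bound in (\ref{A7}) holds for \emph{every} solution with $\sup\|f\|'<\infty$, also with $\mu=0$. This follows by integrating the inequality for each coefficient and summing. We call it the linear estimate.

To prove Lemma~\ref{l1}, use (\ref{g}) to choose $\beta>g\|V\|'_\sigma$ and $\varepsilon>0$ with $\sigma':=\sigma-2\beta-3\varepsilon>0$.
\begin{enumerate}
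\item For $u$ take $\sigma_*=\sigma$, $\eta=-1$ and $\varphi=q=0$. Then (\ref{A6}) holds, and $\|u\|'\le\|V\|'_\sigma<\beta/g$.
\item For $v$ take $\sigma_*=\sigma-\varepsilon$, $\eta=0$, $\varphi=-u$ and $q=\frac12D_nu$.
\item For $r$ reverse the time and take $\sigma_*=\sigma-\beta-2\varepsilon$, $\eta=\hbar^2$ and $\varphi=u+i\hbar v$. All widths are now smaller by at least $\varepsilon$ than those available for $u$ and $v$. Hence $\Phi\le C$, and (\ref{A6}) holds for small $\hbar$.
\end{enumerate}
These bounds are uniform in $n$. For $\hbar=0$ the equations and their truncations are real, so $b^{(n)}$ is real.

The difference between $r$ and its value at $\hbar=0$ obeys a linear equation with drift $u$. Its source is $\frac{i\hbar}2D_nr-i\hbar\Gamma(v,r)-\frac{\hbar^2}2\Gamma(r,r)$. The linear estimate in reversed time, with $\sigma_*=\sigma-\beta-3\varepsilon$, gives the first bound in (\ref{l1e}).

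For the second bound, let a bar mark the solutions for $n=\infty$, and use norms with $\mu=0$. The difference $v-\bar v$ has the source $\frac12(D_n-D_\infty)u$. It is $O(e^{-\mu n})$ at the widths of step 2, by (\ref{A2}). The difference $r-\bar r$ obeys a linear equation with drift $u+i\hbar v+\frac{\hbar^2}2(r+\bar r)$ and source
\[
\tfrac12(D_n-D_\infty)(i\hbar\bar r-\bar v)-\tfrac12D_n(v-\bar v)+\Gamma\big(v-\bar v,\tfrac12(v+\bar v)-i\hbar\bar r\big).
\]
This is $O(e^{-\mu n})$ at widths up to $\sigma-\beta-3\varepsilon$. The linear estimate completes the proof. $\square$

\section{Polynomials with zeros near the unit circle}\label{aB}

We prove Lemma~\ref{l3}. Let $M=\|P_0\|_\infty$. Fix $\omega$, and put $d_j=|1-e^{i(\omega+\theta_j)}|\le2$ and $\Pi(s)=\prod_j(s^2+d_j^2)$. For $s=2\sinh(y/2)\ge y\ge0$, the maximum principle gives
\[
\Pi(s)=e^{Ny}|P_0(e^{-y+i\omega})|^2\le e^{Ns}M^2 .
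\]
Let $z=e^{-1/N+i\omega}$, $s_0=2\sinh(1/2N)$ and $I=\ln(M/|P_0(z)|)\ge0$. Then $\Pi(s)\ge M^2e^{-2I}$ for $s\ge s_0$. If $\nu(s)$ counts the $d_j\le s$, it follows that
\[
(5/2)^{\nu(s)}\le\Pi(2s)/\Pi(s)\le e^{2Ns+2I}\qquad(s\ge s_0).
\]
Summing over the $O(\ln N)$ dyadic scales $s=2^js_0$ gives $\sum_j|1-ze^{i\theta_j}|^{-1}\le CN(\ln N+I)$. Therefore
\[
|P(z)-P_0(z)|\le|P_0(z)|\big(e^{C\eta(\ln N+I)}-1\big).
\]
If $I\le4\ln N$, this is at most $C\eta\ln N\,|P_0(z)|$. Otherwise it is at most $C\eta Me^{-I/2}\le C\eta MN^{-2}\le C\eta\|P_0\|_1$, because $M\le(N+1)\|P_0\|_1$.

Integral means of analytic functions increase with the radius, so the claimed bound holds for the norm of $P-P_0$ on the circle $|z|=e^{-1/N}$. The same fact, applied to the reversed polynomial, shows that passing to the unit circle costs at most a factor $e$. $\square$

\end{document}
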